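\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Trel}{T_{\mathrm{rel}}}

\begin{document}
\begin{frontmatter}
\title{The Lifetime of Twisted States in the Kosterlitz--Thouless Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study Langevin dynamics for the Villain and XY models on the two-dimensional discrete torus of side $L$, at a fixed large inverse temperature $\beta$. The theory of superfluid films predicts that an imposed twist survives for a time that is a power of $L$, with a temperature-dependent exponent. We prove upper and lower bounds which identify this exponent as $2\pi\beta-2+O(1/\beta)$ for the Villain model and as $2\pi\beta+o(\beta)$ for the XY model. The lower bounds hold for the inverse spectral gap as well, and they disprove the conjecture that it is at most of order $L^2$. The main step is a multiscale estimate on the binding of vortices, which gives a meaning to the winding number in the absence of long-range order.
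\end{abstract}
\begin{keyword}
XY model \sep Villain model \sep winding number \sep metastability \sep spectral gap
\end{keyword}
\end{frontmatter}

\section{Introduction}

Our subject is the approach to equilibrium in the spin model
\begin{equation}\label{gibbs}
\mu(d\theta)=\frac1Z\prod_{e\in E}w(\nabla\theta_e)\,d\theta,
\qquad \theta\in(\R/2\pi\Z)^\Lambda,\quad \Lambda=(\Z/L\Z)^2,
\end{equation}
where $E$ is the set of nearest-neighbor edges, oriented rightward or upward, $\nabla\theta_e$ is the increment of $\theta$ along $e$, and
\[
w(s)=\sum_{n\in\Z}e^{-\beta(s+2\pi n)^2/2}\quad\mbox{(Villain)}
\qquad\mbox{or}\qquad w(s)=e^{\beta\cos s}\quad\mbox{(XY)}.
\]
Here $\beta$ is fixed and $L\to\infty$. The dynamics is the Langevin semigroup $P_t$, whose Dirichlet form and relaxation time are
\[
\cE(f)=\int|Df|^2\,d\mu,\qquad \Trel=\sup_f\frac{\mathrm{Var}_\mu f}{\cE(f)},
\]
with $D$ the gradient in the variables $\theta_i$. For a positive integer $k$, let $\mu_k$ be the law of $(\theta_i+2\pi k\,i_1/L)_{i\in\Lambda}$ when $\theta$ has law $\mu$. We measure the lifetime of this twisted state by
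\[
d_k(t):=\|\mu_kP_t-\mu\|_{TV},\qquad \tau_k:=\inf\{t:\ d_k(t)\le1/2\}.
\]

The state $\mu_k$ models a persistent current in a superfluid film. Kosterlitz and Thouless \cite{KT} argued that such a current is metastable, despite the lack of long-range order, because vortices are bound in pairs. According to Ambegaokar, Halperin, Nelson and Siggia \cite{AHNS}, a flow of speed $u$ breaks pairs at a rate per unit area proportional to $u^{2\pi K}$, where $K$ is the renormalized stiffness. With $u\sim1/L$ this gives the prediction
\begin{equation}\label{pred}
\tau_k\approx L^{2\pi K-2},
\end{equation}
and the same dynamic exponent is proposed in \cite{MWJO}. As $\beta\to\infty$, one expects $K=\beta+o(1)$ for the Villain model and $K=\beta+O(1)$ for the XY model.

A different expectation appears in the mathematical literature. Caputo, Ott and Shapira \cite[Section 1]{COS} record the conjecture that the $O(N)$ model with $N\ge2$, in a box of side $L$ in dimension $d\ge2$, has relaxation time at most of order $L^d$ at every fixed temperature and for all boundary conditions. The mean-field analog is true \cite{BM}. The rigorous results closest to ours are one-dimensional: winding classes of the periodic XY chain are shown to be metastable in \cite{CS,COS}, in regimes where $\beta\to\infty$. In two dimensions much is known about equilibrium, cf. \cite{FS,AHPS,EL,GS,PW}. However, we know of no earlier lower bound on $\Trel$ for \eqref{gibbs}, at fixed $\beta$, that grows faster than $L^2$.

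We will prove that for all large $\beta$ and all $L\ge L_0(\beta,k)$,
\begin{equation}\label{main}
\frac{\log\tau_k}{\log L}=
\begin{cases}
2\pi\beta-2+O(1/\beta)&\mbox{for the Villain model},\\
2\pi\beta+o(\beta)&\mbox{for the XY model},
\end{cases}
\end{equation}
where the error terms refer to $\beta\to\infty$. The lower bounds also hold for $\Trel$. Thus the conjecture fails for $d=N=2$, and no single power of $L$ bounds $\Trel$ at all temperatures. For the Villain model, \eqref{main} confirms the exponent in \eqref{pred}, including the constant $-2$, up to an error that vanishes with the temperature. We do not obtain the exact exponent at fixed $\beta$, and our upper bounds concern $\tau_k$ rather than $\Trel$.

A related barrier between winding classes appears in the analysis of a one-dimensional cholesteric energy by Golovaty, Novack and Sternberg \cite{GNS}. There the winding number can change only at a defect, where the modulus drops to zero. The defect has a price that does not depend on the phase jump it carries, and this price is added to the twist energy stored elsewhere. The barrier between winding classes is therefore the price of a defect, and it is attained by opening a defect, slipping the phase by $2\pi$, and closing the defect again. A similar picture holds here at every length scale. A cluster of vortices is treated as a single defect, and whatever its charge, it pays a fixed price to reach the next scale. These prices add up to a logarithmic barrier, like the one between topological sectors of the Ginzburg--Landau energy \cite{Alm}.

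The difficulty at positive temperature is that vortices have positive density, and small clusters can screen large ones. From Fr\"ohlich and Spencer \cite{FS} we borrow the multiscale decomposition into neutral clusters and the use of cutoffs that are flat on smaller clusters. Our clustering rule resembles the error-correction schemes of \cite{Gacs,BH}, and auxiliary random marks go back to \cite{ES}. The additional device here is to retain neutral clusters at random, with a probability chosen so that the conditioned measure keeps a positive definite density. This allows the prices to be collected one scale at a time.

Section 2 contains the resulting estimate on vortex binding, Theorem \ref{binding}. In Section 3 we deduce a barrier between winding classes and the lower bounds, cf. Theorem \ref{lower}. In Section 4 we show that the same binding estimate controls the cost of crossing the barrier, which leads to the result for the Villain model, Theorem \ref{villain}. The XY model is treated in Section 5, cf. Theorem \ref{xy}.

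Throughout, $C$ denotes an absolute constant, while $C_*$ may depend on $w$ and $k$ but not on $L$. From now on $o(1)$ refers to large scales with $w$ and $k$ fixed. Norms and inner products of lattice functions are those of $\ell^2$. Plaquettes are identified with their centers, and balls $B(x,r)$ are taken in the flat torus $(\R/L\Z)^2$.

\section{Vortices that stay bound in neutral clusters}

In this section and the next we allow any weight of the form
\begin{equation}\label{mix}
w(s)=\int\sum_{n\in\Z}\gamma_v(s+2\pi n)\,\rho(dv),\qquad
\gamma_v(s)=\frac{e^{-s^2/2v}}{\sqrt{2\pi v}},
\end{equation}
where $\rho$ is a probability measure on $(0,\infty)$ with finite negative moments of all orders. We assume that numbers $\kappa$ and $\delta$ satisfy
\begin{equation}\label{hyp}
0<\delta\le\delta_0,\qquad e^{-\kappa}\le\delta^{20},\qquad
\rho\big((1/\kappa,\infty)\big)\le\delta^{40},
\end{equation}
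for a sufficiently small absolute constant $\delta_0$. With $C_1$ the absolute constant of Lemma \ref{cutoff} below, we set
\[
a:=(1-C_1\delta)\pi\kappa .
\]
We may assume $a\ge18$. The Villain model corresponds to the point mass at $v=1/\beta$.

We begin by enlarging the probability space. Let $\Gamma$ be the group of pairs $(\theta,\eta)$ with $\eta\in\R^E$ and $\eta\equiv\nabla\theta$ modulo $2\pi$. Its Haar measure is $d\theta$ times counting measure. Under $\PP$, the triple $(\theta,\eta,v)$ has weight $\prod_e\gamma_{v_e}(\eta_e)\rho(dv_e)$, so that $\theta$ has law $\mu$. In addition, each plaquette $x$ carries an independent sequence $U_x$ of independent uniform variables on $[0,1]$. We call an edge \emph{weak} if $v_e>1/\kappa$.

The \emph{charge} $q_x\in\Z$ is the counterclockwise circulation of $\eta$ around $x$, divided by $2\pi$. The charges sum to zero. For a function $g$ on plaquettes, let $\nabla^\perp g_e$ be its value to the left of $e$ minus its value to the right, so that
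\begin{equation}\label{stokes}
\langle\eta,\nabla^\perp g\rangle=2\pi\sum_xg_xq_x .
\end{equation}
To \emph{move} a charge $c$ to a neighboring plaquette means to add $\pm2\pi c$ to the common edge, with the appropriate sign. The \emph{winding number} of a horizontal row of edges is the sum of $\eta$ along it, divided by $2\pi$. If there are no charges, all rows have the same winding number.

Next we introduce the scales
\begin{gather*}
\ell_0=1/\delta,\qquad \ell_{n+1}=M_n\ell_n,\qquad M_n=2^n\delta^{-3},\\
\e_n=\frac{\delta}{(n+1)^2},\qquad r_n=\e_n\ell_{n+1},\qquad h_n=\log\frac{r_n}{8\ell_n}.
\end{gather*}
For small $\delta_0$ we have $M_n\ge\e_n^{-2}$, whence $r_n\ge\ell_n/\delta$ and $h_n\ge\frac13\log M_n$. As $n\to\infty$, we have $h_n\sim\log M_n$ and $\log\ell_{n+1}\sim\log\ell_n$.

A \emph{test of strength} $\lambda\ge2$, applied to an integer $c$ at a plaquette $x$, is declared \emph{positive} if $c\ne0$ or if the entry of $U_x$ reserved for the current stage is less than
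\[
s(\lambda):=\sum_{c\in\Z\setminus\{0\}}e^{-\lambda c^2}\le3e^{-\lambda}.
\]
We now define sets of defects $A_0\supset A_1\supset\cdots$ and fields $\eta^n$ whose charges $q^n$ vanish off $A_n$. Put $\eta^0=\eta$. A plaquette with a weak edge belongs to $A_0$. Any other plaquette $x$ belongs to $A_0$ exactly when a test of strength $\kappa$ on $q_x$ is positive. As long as $\ell_{n+1}\le L/10$, step $n$ is as follows.
\begin{enumerate}
\item[(i)] Let $I_n$ be the set of $x\in A_n$ with no other point of $A_n$ within distance $\ell_{n+1}$. Such an $x$ is kept in $A_{n+1}$ if a test of strength $ah_n$ on $q^n_x$ is positive. Otherwise it is discarded.
\item[(ii)] Select greedily a maximal subset $N_n$ of $A_n\setminus I_n$ with mutual distances greater than $2\ell_{n+1}$. These are the remaining points of $A_{n+1}$.
\item[(iii)] Obtain $\eta^{n+1}$ by moving the charge of each point of $A_n\setminus I_n$ to a nearest point of $N_n$, along a shortest lattice path. Ties are broken by a fixed rule.
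\end{enumerate}
The order of selection in (ii) matters. Cut the torus into squares of side between $\ell_{n+1}/2$ and $\ell_{n+1}$. Color them with at most $C$ colors, so that different squares of one color are more than $2\ell_{n+1}$ apart. Then order the plaquettes first by color and then lexicographically. A chain of dependent decisions stays in one square until its color decreases, so it has diameter at most $C\ell_{n+1}$. Summing over the steps, we obtain the locality property
\begin{equation}\label{local}
\begin{gathered}
\mbox{the values of $\one_{A_n}$, $q^n$ and $\eta^n-\eta$ at any place are determined}\\
\mbox{by the values of $(q,v,U)$ within distance $C\ell_n$.}
\end{gathered}
\end{equation}

\begin{theorem}\label{binding}
Assume \eqref{mix} and \eqref{hyp}. There are numbers $p_n\le\ell_n^{-a+o(1)}$, independent of $L$, such that whenever $\ell_n\le L/10$,
\begin{equation}\label{rare}
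\PP(X\subset A_n)\le p_n^{|X|}\quad\mbox{for every set $X$ of plaquettes.}
\end{equation}
Moreover, if $W$ denotes the common winding number of the rows of $\eta^n$ on the event $A_n=\emptyset$, then
\begin{equation}\label{Wzero}
\PP(A_n=\emptyset,\ W\ne0)\le6e^{-\kappa}.
\end{equation}
\end{theorem}

\begin{remark}
For the Villain model, a vortex has energy about $\pi\beta\log\ell_n$ in a disk of radius $\ell_n$. The theorem says that screening by smaller clusters removes only a small fraction of this price.
\end{remark}

The proof rests on two lemmas. The first explains why a test is sometimes positive on a neutral cluster. Define $f_\lambda(0)=s(\lambda)$ and $f_\lambda(c)=e^{-\lambda c^2}$ for $c\ne0$. Then
\begin{equation}\label{test}
\PP(\mbox{the test is positive}\mid c)=e^{\lambda c^2}f_\lambda(c).
\end{equation}
The function $f_\lambda$ is positive definite on $\Z$, since its Fourier series is $\sum_{c\ne0}e^{-\lambda c^2}(1+\cos cu)\ge0$.

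\begin{lemma}\label{pd}
Let $c_x$, $x\in X$, be finitely many continuous homomorphisms from a locally compact abelian group to $\Z$. Suppose a random element of the group has density proportional to $R\prod_xe^{-\lambda c_x^2}$, where $R\ge0$ is continuous, integrable and positive definite. Then independent tests of strength $\lambda$ on the $c_x$ are all positive with probability at most $(6e^{-\lambda})^{|X|}$.
\end{lemma}

\begin{proof}
For $b\in\Z^X$, let $Z_b$ be the integral of $R$ over $\{c=b\}$. An integrable, continuous, positive definite function has a nonnegative Fourier transform, so
$\sum_bZ_be^{i\langle u,b\rangle}=\int Re^{i\langle u,c\rangle}\ge0$ for all $u$. Fourier inversion gives $Z_b\le Z_0$. By \eqref{test}, the probability in question is
\[
\frac{\sum_bZ_b\prod_xf_\lambda(b_x)}{\sum_bZ_b\prod_xe^{-\lambda b_x^2}}
\le\frac{Z_0\,(2s(\lambda))^{|X|}}{Z_0}.\qedhere
\]
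\end{proof}

The second lemma shows that the prices of different defects are paid on disjoint sets of edges. For $x\in A_j$, the \emph{cluster} of $x$ at level $j$ is the set of points of $A_0$ whose charges have been carried to $x$, including $x$ itself. Its total charge is $q^j_x$. It lies in $B(x,3\ell_j)$, and the paths used to gather it lie in $B(x,5\ell_j)$. The set $A_0$ is the disjoint union of the clusters at level $j$ and those discarded at earlier steps. All clusters and paths are determined by $A_0,\dots,A_j$.

\begin{lemma}\label{cutoff}
Fix possible values of $A_0,\dots,A_n$. Let $\Gamma'$ be the open subgroup of $\Gamma$ on which $q$ vanishes off $A_0$ and all clusters discarded before step $n$ have total charge zero. There are edge fields $\zeta_{j,x}$, indexed by the steps $j\le n$ and by $x\in I_j$, such that
\begin{equation}\label{zeta}
\|\zeta_{j,x}\|^2\le(1+C_1\delta)\frac{2\pi}{h_j},\qquad
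\langle\eta,\zeta_{j,x}\rangle=2\pi q^j_x\quad\mbox{on }\Gamma'.
\end{equation}
Their supports are pairwise disjoint and contain no edge of a plaquette in $A_0$. If $A_n=\emptyset$, the family can be enlarged, with the same support properties, by a field $\zeta_*$ such that $\|\zeta_*\|^2\le2$ and $\langle\eta,\zeta_*\rangle=2\pi W$ on $\Gamma'$.
\end{lemma}

\begin{proof}
The balls $B(y,\ell_{j+1}/2)$, $y\in I_j$, are disjoint. Let $T_j$ be the map of the torus that is the identity outside these balls and that acts radially in each of them, sending the radius $s$ to $(s-2r_j)_+/(1-4\e_j)$. It collapses $B(y,2r_j)$ to $y$, moves points by at most $2r_j$, and has Lipschitz constant at most $(1-4\e_j)^{-1}$. Set $\Psi_j=T_{j-1}\circ\cdots\circ T_0$, with $\Psi_0$ the identity. Then
\begin{equation}\label{Psi}
\mathrm{Lip}\,\Psi_j\le1+C\delta,\qquad |\Psi_j(z)-z|\le3\delta\ell_j .
\end{equation}
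If $i<j$ and $y\in I_i$, then $\Psi_i$ maps $B(y,r_i+1)$ into $B(y,2r_i)$. Hence $\Psi_j$ is constant on $B(y,r_i+1)$.

Let $\chi(s)$ equal $1$ for $s\le4\ell_j$, vanish for $s\ge r_j/2$, and be affine in $\log s$ in between. For $x\in I_j$, put $\tilde g(z)=\chi(|\Psi_j(z)-x|)$. Let $g$ assign to each plaquette the mean of $\tilde g$ over it, and let $\zeta_{j,x}=\nabla^\perp g$. Then $g=1$ on $B(x,3\ell_j+1)$, $g=0$ outside $B(x,r_j-1)$, and $g$ is constant on each $B(y,r_i)$ with $y\in I_i$, $i<j$.

These three properties show that the supports are disjoint. They also show that $g$ equals $1$ on the cluster of $x$, vanishes on the other clusters at level $j$, and is constant on each earlier discarded cluster, in each case including the neighboring plaquettes. So $\zeta_{j,x}$ vanishes on the edges of plaquettes in $A_0$, and \eqref{stokes} gives the identity in \eqref{zeta}.

Where $\nabla\tilde g\ne0$, \eqref{Psi} gives $|z-x|=(1+O(\delta))|\Psi_j(z)-x|$. By Jensen's inequality,
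\[
\|\nabla^\perp g\|^2\le\int|\nabla\tilde g|^2\,dz
\le\frac{1+C\delta}{h_j^2}\int_{4(1-C\delta)\ell_j}^{(1+C\delta)r_j/2}\frac{2\pi\,ds}{s}
\le(1+C_1\delta)\frac{2\pi}{h_j}.
\]

Finally, suppose $A_n=\emptyset$. Lift $\Psi_n$ to the plane, and let $g_*$ be the plaquette mean of its second component, divided by $L$. Then $g_*(x)-x_2/L$ is periodic, so $\zeta_*=\nabla^\perp g_*$ is defined on the torus. As above, $\|\zeta_*\|^2\le(\mathrm{Lip}\,\Psi_n)^2\le2$. The field $\zeta_*$ vanishes between plaquettes of any ball $B(y,r_i)$ with $y\in I_i$, $i<n$. This gives the support properties, and it shows that $\zeta_*$ vanishes wherever a charge has been moved. Since $\eta^n$ has no charges on $\Gamma'$, \eqref{stokes} yields
\[
\langle\eta,\zeta_*\rangle=\langle\eta^n,\zeta_*\rangle
=\langle\eta^n,\nabla^\perp(x_2/L)\rangle=2\pi W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{binding}]
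We start with $A_0$. By Fourier expansion, the law of $v$ is $\rho^{\otimes E}$ weighted by a constant multiple of $\sum_J\prod_ee^{-v_eJ_e^2/2}$, where $J$ runs over the divergence-free elements of $\Z^E$. This weight is non-increasing in each $v_e$. By the Harris inequality, any $j$ given edges are all weak with probability at most $\delta^{40j}$. Each edge borders two plaquettes, so every plaquette of a set $X_1$ has a weak edge with probability at most $(4\delta^{20})^{|X_1|}$.

Given $v$, the density on $\Gamma$ is proportional to $e^{-Q_0}$, where $Q_0=\sum_e\eta_e^2/(2v_e)$. For a set $X_2$ of plaquettes with no weak edges, Cauchy--Schwarz gives
\begin{equation}\label{plaq}
\kappa\sum_{x\in X_2}q_x^2\le\frac{2\kappa}{\pi^2}\sum_{e\text{ an edge of }X_2}\eta_e^2 .
\end{equation}
Since $2/\pi^2<1/2$, subtracting the left side from $Q_0$ leaves a positive definite quadratic form. Lemma \ref{pd} then bounds the conditional probability of $X_2\subset A_0$ by $(6e^{-\kappa})^{|X_2|}$. Summing over the partitions $X=X_1\cup X_2$, we obtain \eqref{rare} for $n=0$ with $p_0=10\delta^{20}$.

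Now condition on $v,A_0,\dots,A_n$. This fixes the tests made so far and their outcomes. The negative tests restrict $(\theta,\eta)$ to $\Gamma'$. Let the positive tests have strengths $\lambda_i$ and concern the charges $c_i$, which are homomorphisms on $\Gamma'$. By \eqref{test}, the conditional density on $\Gamma'$ is proportional to
\[
e^{-Q_0}\prod_ie^{\lambda_ic_i^2}f_{\lambda_i}(c_i).
\]
For $X_1\subset I_n$ we write this as $R\prod_{x\in X_1}e^{-ah_n(q^n_x)^2}$, where
\[
R=e^{-Q}\prod_if_{\lambda_i}(c_i),\qquad
Q=Q_0-\sum_i\lambda_ic_i^2-ah_n\sum_{x\in X_1}(q^n_x)^2 .
\]
Extend $Q$ to a quadratic form on $\R^E$ by expressing each cluster charge through \eqref{zeta}. The corresponding subtracted term satisfies
\[
\frac{ah_j}{4\pi^2}\langle\eta,\zeta_{j,x}\rangle^2
\le(1-C_1^2\delta^2)\,\frac\kappa2\sum_{e\in\operatorname{supp}\zeta_{j,x}}\eta_e^2 .
\]
The initial positive tests are controlled by \eqref{plaq}, and involve only edges of plaquettes in $A_0$. By Lemma \ref{cutoff}, all these bounds use disjoint sets of edges, none of them weak. Thus $Q$ is positive definite, and $R$ is an integrable product of positive definite functions. Lemma \ref{pd} gives
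\begin{equation}\label{survive}
\PP(X_1\subset A_{n+1}\mid v,A_0,\dots,A_n)\le(6e^{-ah_n})^{|X_1|}.
\end{equation}
If $A_n=\emptyset$, we may instead subtract $\kappa W^2$, using $\zeta_*$. A test on $W$ is positive whenever $W\neq0$, so the same lemma proves \eqref{Wzero}.

Suppose next that $X\subset A_{n+1}$, and split $X$ into $X_1\subset I_n$ and $X_2\subset N_n$. Each point of $X_2$ has a partner in $A_n\setminus I_n$ within distance $\ell_{n+1}$, for which there are at most $5\ell_{n+1}^2$ choices. By the separation of $N_n$, these partners are distinct and lie outside $X$. Combining \eqref{rare} at level $n$ with \eqref{survive}, and summing over the splittings and the partners, we obtain \eqref{rare} at level $n+1$ with
\[
p_{n+1}=p_n\big(6e^{-ah_n}+u_n\big),\qquad u_n:=5\ell_{n+1}^2p_n .
\]

It remains to solve this recursion. We have $6e^{-ah_n}\le M_n^{-3}$ and $u_0=50\delta^{12}\le M_0^{-3}$. If $u_n\le M_n^{-3}$, then
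\[
u_{n+1}\le2M_{n+1}^2M_n^{-3}u_n=8u_n/M_n\le M_{n+1}^{-3}.
\]
Hence these inequalities hold for all $n$, and $u_n$ decays faster than any exponential in $n$. Therefore $p_{n+1}/p_n\le M_n^{-a+o(1)}$, and so $p_n\le\ell_n^{-a+o(1)}$.
\end{proof}

\section{A free energy barrier leading to slow relaxation}

We now show that the winding number of Theorem \ref{binding} changes slowly under the dynamics.

\begin{theorem}\label{lower}
Assume \eqref{mix} and \eqref{hyp}, and let $z<2a-2-12/a$. Then $\Trel\ge L^z$ for all large $L$, and for every positive integer $k$,
\[
\liminf_{L\to\infty}d_k(L^z)\ge1-6e^{-\kappa}.
\]
\end{theorem}

\begin{remark}
The proof uses only an upper bound on the Dirichlet form of one function. The Dirichlet form of the heat-bath dynamics, with rate one at each site, is at most $C_*\cE$ by the one-site Poincar\'e inequality. So the theorem holds for that dynamics too.
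\end{remark}

For the rest of the paper, let $m$ be the first level with $\ell_m\ge L^{3/a}$, and write $\ell=\ell_m$. Then
\begin{equation}\label{level}
\ell=L^{3/a+o(1)},\qquad \PP(A_m\ne\emptyset)\le L^2p_m\le L^{-1+o(1)}.
\end{equation}
Let $\sigma$ be the fraction of rows on which $\eta^m$ has winding number at least $1$. The barrier is the event $\mathcal B=\{1/4\le\sigma\le3/4\}$.

\begin{lemma}\label{barrier}
We have $\EE\big[|A_m|\one_{\mathcal B}\big]\le L^{4-2a+o(1)}$.
\end{lemma}

\begin{proof}
By \eqref{rare}, the event $|A_m|>\log L$ has probability at most $(L^2p_m)^{\log L}$. This is smaller than any power of $L$, and $|A_m|\le L^2$, so we may assume $|A_m|\le\log L$.

Let $n$ be the last level with $\ell_n\le L/\log^2L$, so that $\ell_n=L^{1-o(1)}$. The field $\eta^n-\eta^m$ is supported within distance $C\ell_n$ of $A_m$, and so it meets only $o(L)$ rows. If $|A_n|\le1$, then $\eta^n$ has no charges, since the total charge is zero. All its rows then have the same winding number, and $\mathcal B$ cannot occur for large $L$. The lemma follows from $\PP(|A_n|\ge2)\le L^4p_n^2$.
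\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Define
\[
\Phi=\min\{1,(3\sigma-1)_+\},\qquad F(\theta)=\EE[\Phi\mid\theta].
\]
Given $\theta$, the pairs $(\eta_e,v_e)$ and the sequences $U_x$ are independent. For an edge or a plaquette $\iota$, let a superscript $\iota$ indicate that the corresponding variable has been resampled. We first claim that
\begin{equation}\label{influence}
\Sigma:=\sum_\iota\EE(\Phi-\Phi^\iota)^2\le L^{2-2a+12/a+o(1)}.
\end{equation}

By \eqref{local}, the field $\eta^m-(\eta^m)^\iota$ is supported within distance $C\ell$ of $\iota$. Thus $|\sigma-\sigma^\iota|\le C\ell/L$, and $\Phi\ne\Phi^\iota$ forces both configurations to lie in $\mathcal B$. Suppose that neither $A_m$ nor $A_m^\iota$ has a point within distance $C\ell+1$ of $\iota$. Then the difference field has no charges. Its winding number is therefore the same on all rows, and it is zero on distant rows, so $\sigma=\sigma^\iota$. Since the two configurations have the same law,
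\[
\Sigma\le\frac{C\ell^2}{L^2}\sum_\iota\PP\big(\mathcal B,\ \mathrm{dist}(\iota,A_m)\le C\ell\big)
\le\frac{C\ell^4}{L^2}\,\EE\big[|A_m|\one_{\mathcal B}\big].
\]
Now \eqref{level} and Lemma \ref{barrier} give \eqref{influence}.

Next we differentiate $F$. Choose real representatives of $\theta$ and write $\eta=\nabla\theta+2\pi\mathbf n$. Charges and winding numbers depend only on the integer field $\mathbf n$, so $\Phi$ is a function of $(\mathbf n,v,U)$. The conditional weight of $(\mathbf n_e,v_e)$ is $\gamma_{v_e}(\eta_e)\rho(dv_e)/w(\nabla\theta_e)$. Consequently,
\[
\frac{\partial F}{\partial\theta_i}
=\sum_{e\ni i}\pm\,\mathrm{Cov}\Big(\Phi,\frac{\eta_e}{v_e}\,\Big|\,\theta\Big)
=\sum_{e\ni i}\pm\,\EE\Big[(\Phi-\Phi^e)\frac{\eta_e}{v_e}\,\Big|\,\theta\Big].
\]
We have $s^2\gamma_v(s)\le Cv\gamma_{2v}(s)$ and $\sum_n\gamma_v(s+2\pi n)\le C(1+v^{-1/2})$. These bounds justify the differentiation, and they give
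\begin{equation}\label{moments}
\EE\Big[\frac{\eta_e^2}{v_e^2}+\frac1{v_e}\,\Big|\,\theta\Big]
\le\frac{C}{\min w}\int(v^{-1}+v^{-3/2})\,\rho(dv)\le C_* .
\end{equation}
By Cauchy--Schwarz, $\cE(F)\le C_*\Sigma$. The Efron--Stein inequality, applied conditionally on $\theta$, gives $\EE(\Phi-F)^2\le\Sigma$. The spectral theorem gives $\|P_tF-F\|_{L^2(\mu)}^2\le t\cE(F)$. Hence
\begin{equation}\label{frozen}
\sup_{0\le t\le L^z}\EE(P_tF-\Phi)^2\to0 .
\end{equation}

Finally, let $\PP_k$ be the image of $\PP$ under the twist, which adds $2\pi k\,i_1/L$ to $\theta_i$ and $2\pi k/L$ to $\eta$ on horizontal edges. Its $\theta$-marginal is $\mu_k$. By the symmetry $(\theta,\eta)\to-(\theta,\eta)$ and \eqref{moments}, its relative entropy with respect to $\PP$ is
\[
\frac12\Big(\frac{2\pi k}{L}\Big)^2\sum_{e\text{ horizontal}}\EE[1/v_e]\le C_* .
\]
The entropy inequality gives $\PP_k(S)\le(C_*+\log2)/\log(1/\PP(S))$ for any event $S$. So \eqref{frozen} holds under $\PP_k$ as well.

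The twist leaves $(q,v,U)$ unchanged and raises every winding number by $k$. It never decreases $\Phi$, and it changes $\Phi$ from $0$ to $1$ on the event $\{A_m=\emptyset,\ W=0\}$. By \eqref{Wzero} and \eqref{level},
\begin{equation}\label{separate}
\mu_k(P_tF)-\mu(F)\ge1-6e^{-\kappa}-o(1)\quad\mbox{for }0\le t\le L^z .
\end{equation}
Since $0\le F\le1$, this proves the bound on $d_k$. Also, $\mathrm{Var}_\mu F$ stays bounded away from zero, for otherwise the entropy inequality would contradict \eqref{separate} at $t=0$. Thus $\Trel\ge1/(C_*\Sigma)\ge L^z$ for large $L$.
\end{proof}

\section{Unwinding by a single vortex pair}

It turns out that for the Villain model the barrier of the previous section is sharp, including the contribution of the positions of the two defects.

\begin{theorem}\label{villain}
Consider the Villain model. There are absolute constants $\beta_0$ and $C$ such that, for every $\beta\ge\beta_0$ and every positive integer $k$, the exponents $z_\pm=2\pi\beta-2\pm C/\beta$ satisfy
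\[
\liminf_{L\to\infty}d_k(L^{z_-})\ge1-6e^{-\beta},\qquad
\lim_{L\to\infty}d_k(L^{z_+})=0 .
\]
For all large $L$ one has $L^{z_-}\le\tau_k\le L^{z_+}$ and $\Trel\ge L^{z_-}$.
\end{theorem}

To cross the barrier we create a vortex pair, carry one vortex $k$ times around the torus, and annihilate the pair. We first describe this path for a general weight.

Let $b_0,\dots,b_J=b_0$ be a path of neighboring plaquettes with $J\le C_*L$, whose lift to the plane has displacement $(0,kL)$. Let $2\pi\mathbf n_j$ be the field produced by moving a unit charge along the first $j$ steps. Write its projection onto the orthogonal complement of the gradients as
\[
\alpha_j=2\pi\mathbf n_j+\nabla\phi_j,\qquad \phi_j:\Lambda\to\R\ \mbox{ of mean zero}.
\]
For $j\le s<j+1$, interpolate $\phi_s$ linearly and put $\alpha_s=2\pi\mathbf n_j+\nabla\phi_s$. Then $\xi_s:=(\phi_s,\alpha_s)$ is an element of $\Gamma$ with charge $\one_{b_j}-\one_{b_0}$.

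\begin{lemma}\label{path}
We have $\phi_0=0$, and $\phi_J(i)$ equals $2\pi k\,i_1/L$ plus a constant, modulo $2\pi$. Moreover, for $j\le s<j+1$,
\begin{gather*}
\|\nabla(\phi_{j+1}-\phi_j)\|\le2\pi,\qquad \|\phi_{j+1}-\phi_j\|^2\le C\log L,\\
\|\alpha_s\|^2\le4\pi\log(1+|b_j-b_0|)+C_* .
\end{gather*}
\end{lemma}

\begin{proof}
The field $\alpha_J$ has neither charge nor divergence, so it is constant in each direction. Its row and column sums are $2\pi k$ and $0$, and this identifies $\phi_J$.

Up to sign, $\nabla(\phi_{j+1}-\phi_j)$ is the projection of $2\pi\one_e$ onto the gradients, for some edge $e$. This gives the first bound. It also shows that the Laplacian of $\phi_{j+1}-\phi_j$ is a dipole of strength $2\pi$. By Parseval's identity, $\|\phi_{j+1}-\phi_j\|^2\le CL^{-2}\sum_{p\ne0}|p|^{-2}\le C\log L$, the sum being over the lattice frequencies.

Finally, split $\alpha_s$ orthogonally into a gradient, a field constant in each direction, and a field of the form $\nabla^\perp g$. The first has norm at most $2\pi$, and the second has norm at most $CJ/L$. The squared norm of the third is $4\pi^2$ times the effective resistance between $b_0$ and $b_j$. By the standard estimate for the Green's function of the discrete torus, this resistance is $\pi^{-1}\log(1+|b_j-b_0|)+O(1)$, uniformly in $L$.
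\end{proof}

Let $G$ be an event, and suppose that random variables $Y_s\ge0$ satisfy
\begin{equation}\label{density}
\EE[\one_G\,h(\theta+\phi_s)]=\EE[Y_s\,h(\theta)]\quad\mbox{for all }h\ge0 .
\end{equation}
We allow the path to be random, and we let $Y$ be the average of $\int_0^JY_s\,ds$ over its law. Since $\mu$ is invariant under global rotations, $\theta+\phi_J$ has law $\mu_k$. For a smooth $g$ with $|g|\le1$, integration along the path therefore gives
\[
|\mu_k(g)-\mu(g)|\le2\PP(G^c)+C\sqrt{\log L}\ \EE\big[Y|Dg|\big].
\]
Take $g=P_tf$ with $|f|\le1$. Then $\mu(g)=\mu(f)$, and $\cE(g)\le1/t$ by the spectral theorem. We conclude that
\begin{equation}\label{flow}
d_k(t)\le2\PP(G^c)+C\Big(\frac{\log L}{t}\,\EE Y^2\Big)^{1/2}.
\end{equation}
Averaging over paths is a standard way to bound a resistance, and it is used in \cite{CS} to capture the entropy of a phase slip.

We now specialize to the Villain model, where $v$ is deterministic and there are no weak edges for $\kappa=\beta$. For large $\beta$, condition \eqref{hyp} holds with $\kappa=\beta$ and $\delta=\beta^{-2}$, so that
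\begin{equation}\label{avalue}
a=\pi\beta-C_1\pi/\beta .
\end{equation}
We take $G=\{A_m=\emptyset\}$, an event determined by $(q,U)$. Let $S_{xy}$ be the event that $(q-\one_y+\one_x,U)$ belongs to $G$. The next lemma says that an inserted pair can be located again.

\begin{lemma}\label{pair}
Uniformly over pairs with $|x-y|\ge L^{1/4}$,
\[
\PP(S_{xy})\le\ell^4|x-y|^{-2a+o(1)}.
\]
Each configuration belongs to $S_{xy}$ for at most $C\ell^4$ such pairs.
\end{lemma}

\begin{proof}
Note that $\ell=o(L^{1/4})$ by \eqref{level}. On $S_{xy}$, compare the clustering procedures for $q$ and for $q-\one_y+\one_x$. By \eqref{local}, $A_m$ lies in $B(x,C\ell)\cup B(y,C\ell)$. Also, $q^m$ is the sum of $\one_y-\one_x$ and the charge of an edge field supported in these two balls. The total of $q^m$ is therefore $-1$ near $x$ and $+1$ near $y$. In particular, $A_m$ meets both balls. If $S_{x'y'}$ also occurs, then $x'$ and $y'$ lie within $C\ell$ of $\{x,y\}$, which proves the second assertion.

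Let $n\ge m$ be the last level with $\ell_n\le|x-y|/10$. Up to that level no charge is moved from one ball to the other, so $A_n$ still meets both. By \eqref{rare}, $\PP(S_{xy})\le C\ell^4p_n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{villain}]
The lower bounds follow from Theorem \ref{lower} and \eqref{avalue}.

For the upper bound, fix a path and a time $j\le s<j+1$, and write $(x,y)=(b_0,b_j)$. Haar measure is invariant under translation by $\xi_s$, so \eqref{density} holds with
\[
Y_s=\one_{S_{xy}}\exp\Big(\beta\langle\eta,\alpha_s\rangle-\frac\beta2\|\alpha_s\|^2\Big).
\]
The key observation is the identity
\[
-\frac\beta2\|\eta\|^2+2\beta\langle\eta,\alpha_s\rangle-\beta\|\alpha_s\|^2
=-\frac\beta2\|\eta-2\alpha_s\|^2+\beta\|\alpha_s\|^2 .
\]
Translating by $2\xi_s$ turns $S_{xy}$ into $S_{yx}$, and so
\begin{equation}\label{reflect}
\EE Y_s^2=e^{\beta\|\alpha_s\|^2}\,\PP(S_{yx}).
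\end{equation}
Thus the rarity of free vortices, which produced the lower bound, also controls the upper bound. By Lemmas \ref{path} and \ref{pair},
\begin{equation}\label{second}
\EE Y_s^2\le
\begin{cases}
C_*L^{\pi\beta}&\mbox{if }|x-y|<L^{1/4},\\
\ell^4L^{4\pi\beta-2a+o(1)}&\mbox{if }|x-y|\ge L^{1/4}.
\end{cases}
\end{equation}

We choose $b_0$ uniformly among the plaquettes and, independently, $u$ uniformly in $[0,1]$. Consider the polygon with vertices $b_0$, $b_0+(uL/4,L/2)$ and $b_0+(0,L)$. Follow each side within distance $C$ by a monotone lattice path, and repeat the resulting loop $k$ times. At vertical distance $r$ from $b_0$ on the torus, the horizontal displacement of the polygon is uniform on $[0,r/2]$. Hence the expected number $\nu_{xy}$ of steps with $(b_0,b_j)=(x,y)$ satisfies
\[
\nu_{xy}\le\frac{C_*}{L^2(1+|x-y|)},\qquad
\sum_{x,y}\nu_{xy}\le C_*L,\qquad
\sum_{x,y}\nu_{xy}^2\le\frac{C_*\log L}{L^2}.
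\]

Write $Y=\sum_{x,y}Y^{xy}$, where $Y^{xy}$ collects the contributions of these steps. It is supported on $S_{xy}$, and by Minkowski's inequality $\EE(Y^{xy})^2$ is at most $\nu_{xy}^2$ times the bound in \eqref{second}. For the close pairs we use the triangle inequality. For the distant pairs, at most $C\ell^4$ terms are nonzero at once, by Lemma \ref{pair}. Therefore
\[
\EE Y^2\le C_*L^{2+\pi\beta}+\ell^8L^{4\pi\beta-2a-2+o(1)}
\le L^{4\pi\beta-2a-2+24/a+o(1)}.
\]
By \eqref{avalue}, the last exponent is $2\pi\beta-2+O(1/\beta)$. Since $\PP(G^c)\to0$ by \eqref{level}, inequality \eqref{flow} gives $d_k(L^{z_+})\to0$. The bounds on $\tau_k$ follow because $d_k$ is non-increasing.
\end{proof}

\section{The case of the cosine interaction}

Last, we turn to the XY model, for which the conjecture in \cite{COS} is stated.

\begin{theorem}\label{xy}
Consider the XY model. For every $\e>0$ there is a $\beta_0$ such that, for every $\beta\ge\beta_0$, every positive integer $k$ and all large $L$,
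\[
\Trel\ge L^{(2\pi-\e)\beta}\qquad\mbox{and}\qquad
L^{(2\pi-\e)\beta}\le\tau_k\le L^{2\pi\beta+12\sqrt\beta+3}.
\]
\end{theorem}

We will use the following theorem of Hartman and Watson \cite{HW}; see \cite{AHPS} for the use of Gaussian mixtures in this subject. For each $\beta>0$ there is a probability measure $\rho$ on $(0,\infty)$ such that
\begin{equation}\label{HW}
\int e^{-n^2v/2}\,\rho(dv)
=\frac{\int_{-\pi}^\pi e^{\beta\cos s}\cos ns\,ds}{\int_{-\pi}^\pi e^{\beta\cos s}\,ds}
\quad\mbox{for all }n\in\Z .
\end{equation}

\begin{proof}[Proof of Theorem \ref{xy}]
Comparing Fourier coefficients, we see from \eqref{HW} that $e^{\beta\cos s}$ is a constant multiple of \eqref{mix}. The right side of \eqref{HW} decays faster than any power of $n$, and it is at least $e^{-1/2}\rho((0,n^{-2}])$. So all negative moments of $\rho$ are finite.

For $n=\lfloor u\sqrt\beta\rfloor$, Laplace's method shows that the right side of \eqref{HW} tends to $e^{-u^2/2}$ as $\beta\to\infty$. By the continuity theorem for Laplace transforms, $\beta v\to1$ in probability under $\rho$. Hence, for any fixed $\delta\le\delta_0$, condition \eqref{hyp} holds with $\kappa=(1-\delta)\beta$ once $\beta$ is large. Taking $\delta$ small in terms of $\e$, we obtain both lower bounds from Theorem \ref{lower}.

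For the upper bound we apply \eqref{flow} with a single vertical path. Let $H(\theta)=-\beta\sum_e\cos\nabla\theta_e$. The addition formula gives
\[
H(\theta+\phi_s)-H(\theta)\le\frac\beta2\|\alpha_s\|^2+X_s,\qquad
X_s:=\beta\sum_e\sin(\nabla\theta_e)\sin\alpha_{s,e}.
\]
To control $X_s$, note that for any $g\in\R^E$,
\begin{equation}\label{subg}
\EE\exp\Big(\beta\sum_eg_e\sin\nabla\theta_e\Big)\le e^{\beta\|g\|^2/2}.
\end{equation}
Indeed, $\beta\cos s+\beta g_e\sin s=\beta_e\cos(s-s_e)$ for some $s_e$, with $\beta_e=\beta\sqrt{1+g_e^2}$. The function $e^{\beta_e\cos s}$ has nonnegative Fourier coefficients, so removing the shifts $s_e$ can only increase the partition function. Then \eqref{subg} follows from $0\le\beta_e-\beta\le\beta g_e^2/2$.

By Lemma \ref{path}, $\|\alpha_s\|^2\le4\pi\log L+C_*\le13\log L$ for large $L$. Thus \eqref{subg} gives
\[
\PP\big(X_s>12\sqrt\beta\log L\big)\le L^{-5}.
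\]
By the same lemma, $s\mapsto X_s$ is Lipschitz with constant $C\beta L$. A union bound over a grid of mesh $1/L$ in $[0,J]$ produces a set $G$ of configurations $\theta$, with $\mu(G)\to1$, on which
\[
e^{H(\theta+\phi_s)-H(\theta)}\le B:=C_*L^{2\pi\beta+12\sqrt\beta}\quad\mbox{for all }s .
\]
Now \eqref{density} holds with $Y_s(\theta)=\one_G(\theta-\phi_s)e^{H(\theta)-H(\theta-\phi_s)}$. Since $Y_s\le B$ and $\EE Y_s\le1$, we have $\EE Y_s^2\le B$, and hence $\EE Y^2\le C_*L^2B$. Inequality \eqref{flow} shows that $d_k(L^{2\pi\beta+12\sqrt\beta+3})\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled and J. Shapiro, Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models, arXiv:2110.09498.
\bibitem{Alm} L. Almeida, Threshold transition energies for Ginzburg--Landau functionals, Nonlinearity 12 (1999).
\bibitem{AHNS} V. Ambegaokar, B. I. Halperin, D. R. Nelson and E. D. Siggia, Dynamics of superfluid films, Phys. Rev. B 21 (1980), 1806--1826.
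\bibitem{BM} S. Becker and A. Menegaki, Spectral gap in mean-field $O(n)$-model, Comm. Math. Phys. 380 (2020).
\bibitem{BH} S. Bravyi and J. Haah, Quantum self-correction in the 3D cubic code model, Phys. Rev. Lett. 111 (2013), 200501.
\bibitem{COS} P. Caputo, S. Ott and A. Shapira, Relaxation time and topology in 1D $O(N)$ models, arXiv:2407.12610.
\bibitem{CS} C. Cosco and A. Shapira, Topologically induced metastability in periodic XY chain, arXiv:2001.07950.
\bibitem{ES} R. G. Edwards and A. D. Sokal, Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm, Phys. Rev. D 38 (1988), 2009--2012.
\bibitem{EL} D. van Engelenburg and M. Lis, An elementary proof of phase transition in the planar XY model, Comm. Math. Phys. 399 (2023).
\bibitem{FS} J. Fr\"ohlich and T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, Comm. Math. Phys. 81 (1981), 527--602.
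\bibitem{Gacs} P. G\'acs, Reliable cellular automata with self-organization, J. Stat. Phys. 103 (2001), 45--267.
\bibitem{GS} C. Garban and A. Sep\'ulveda, Quantitative bounds on vortex fluctuations in 2d Coulomb gas and maximum of the integer-valued Gaussian free field, Proc. London Math. Soc. 127 (2023).
\bibitem{GNS} D. Golovaty, M. Novack and P. Sternberg, A one-dimensional variational problem for cholesteric liquid crystals with disparate elastic constants, arXiv:2008.04492.
\bibitem{HW} P. Hartman and G. S. Watson, ``Normal'' distribution functions on spheres and the modified Bessel functions, Ann. Probab. 2 (1974), 593--607.
\bibitem{KT} J. M. Kosterlitz and D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, J. Phys. C 6 (1973), 1181--1203.
\bibitem{MWJO} P. Minnhagen, O. Westman, A. Jonsson and P. Olsson, New exponent for the nonlinear $IV$ characteristics of a two dimensional superconductor, Phys. Rev. Lett. 74 (1995), 3672--3675.
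\bibitem{PW} J. Park and W. Wu, Two dimensional Villain model in the BKT phase, arXiv:2610.10083.
\end{thebibliography}
\end{document}
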